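# Explicit Fargues–Scholze parameters of wildly ramified supercuspidal representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-archimedean local field of any residue characteristic. We consider representations containing a character of a compact open subgroup whose geometric intertwining reduces to its normalizer. We prove that the Fargues–Scholze parameter of such a representation is computed by the cohomology of explicit open subsets of the affine Grassmannian, twisted by a Lang local system. The formula holds on inertia in general, and on the whole Weil group under a rationality condition. The examples include epipelagic representations and wild representations of unbounded depth.

## 1. Introduction

Let $F$ be a non-archimedean local field of residue characteristic $p$, and $G$ a connected reductive group over $F$. Fargues and Scholze [FS] attach a semisimple $L$-parameter $\phi_\pi$ to each irreducible smooth $\overline{\mathbb Q}_\ell$-representation $\pi$ of $G(F)$. When $\pi$ is compactly induced, the explicit local Langlands correspondence asks for $\phi_\pi$ in terms of the inducing datum. For Yu's tame supercuspidal representations, Cotner and Feng [CF] have computed $\phi_\pi$ on inertia.

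Much less is known in the wild case. There are results for $\mathrm{GL}_n$ ([IT], [BH]) and, through endoscopy, for classical groups (see [Tam]). Over function fields, certain representations of positive depth occur in rigid automorphic forms on $\mathbb P^1$, which give generalized Kloosterman sheaves ([HNY], [Yun], [JKY]). That construction is global and does not apply to $p$-adic fields.

Mieda [Mi] proposed to compute parameters from the geometry of the Lubin–Tate tower. He showed that a class on the reduction of an affinoid survives in the tower if it survives under $H_c\to H$, and applied this to depth zero and simple supercuspidal representations. Onishi [On] and Takaya [Tak] have used special affinoids for further tame representations, the latter for general groups. In each case one has to find the affinoid and compute its reduction by hand.

Here we attach a space directly to the inducing datum and prove that its cohomology gives the parameter. The proof is uniform in $G$, $F$, $p$ and the depth.

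Let $\varpi$ be a uniformizer of $F$, $\mathbb F_q$ the residue field, $k=\overline{\mathbb F}_q$, and $C$ a completed algebraic closure of $\breve F$. For a perfect $\mathbb F_q$-algebra $R$, let $W(R)$ be the ring of $\mathcal O_F$-Witt vectors, with Frobenius $\varphi$. Fix a parahoric model $\mathcal G$ of $G$, and put $L^+\mathcal G(R)=\mathcal G(W(R))$ and $LG(R)=G(W(R)[1/\varpi])$.

Let $P\subset L^+\mathcal G$ be a closed connected subgroup over $\mathbb F_q$ containing a congruence subgroup. Let $\theta$ be a smooth character of $H=P(\mathbb F_q)$, of order prime to $\ell\ne p$. The Lang map $h\mapsto h\varphi(h)^{-1}$ is a right $H$-torsor over $P$. We write $\mathcal L$ for the local system associated with this torsor and $\theta$.

**Definition 1.1.** The pair $(P,\theta)$ is *rigid* if there is a group $N$, with $P(k)\subset N\subset G(\breve F)$, such that the following hold.

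- (a) $\mathcal L$ is multiplicative, and $P$ is the product of a pro-unipotent group and a torus central in $LG$.
- (b) $N$ normalizes $(P,\mathcal L)$, and every bounded subset of $G(\breve F)$ meets only finitely many cosets in $N/P(k)$.
- (c) For every algebraically closed field $K\supset k$ and every $g\in LG(K)\setminus NP(K)$, the sheaf $\mathcal L$ and its $g$-conjugate are non-isomorphic on the identity component of $P_K\cap gP_Kg^{-1}$.

Condition (c) is a geometric form of Mackey's criterion.

Let $\xi$ generate the kernel of $W(\mathcal O_{C^\flat})\to\mathcal O_C$. For $w\in N$, consider the elements $A\in\mathcal G(W(\mathcal O_{C^\flat})[1/\xi])$ such that

- $A\equiv w$ modulo $[u]$ for some pseudo-uniformizer $u$, and
- the image $e(A)$ of $A$ in $\mathcal G(W(C^\flat))$ lies in $P(C^\flat)$.

These conditions define an open subspace $X_w$ of the $B_{\mathrm{dR}}^+$-affine Grassmannian $\mathrm{Gr}_G$, which we call the *tube* of $w$. The sheaf $e^*\mathcal L$ descends to a local system $\mathcal L_w$ on $X_w$.

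Let $V$ be an algebraic representation of a finite Galois form of ${}^LG$, and $\mathcal S_V$ its Satake sheaf. We may and do assume that $(2\rho)(-1)\in\widehat G$ acts on $V$ by a scalar $(-1)^{|V|}$. Put
$$H^i_w(V)=H^i_c(X_{w,C},\mathcal S_V\otimes\mathcal L_w),\qquad H_w(V)=\bigoplus_iH^i_w(V).$$
The inertia group $I_F$ acts on these spaces. If $w\in G(F)$, the maps $A\mapsto\varphi(A)$ and $h\mapsto\varphi(h)$ define a Weil descent datum $\Phi$ on them. For minuscule $V$, we are taking the cohomology of a rank one local system on an open subset of a flag variety.

**Theorem 1.2.** *Let $(P,\theta)$ be rigid, and let $\pi$ be an irreducible smooth representation of $G(F)$ containing $\theta$.*

*(i) For every $V$ we have*
$$(V\circ\phi_\pi)|_{I_F}\cong\Bigl(\bigoplus_{w\in N/P(k)}H_w(V)\Bigr)^{\mathrm{ss}}.$$

*(ii) Put $J=N\cap G(F)$. Assume that $N=JP(k)$ and that $\pi$ contains a character $\tilde\theta$ of $J$ extending $\theta$. For $w\in J$, let $W_F$ act on $H^i_w(V)$ through the descent datum $(-1)^{i+|V|}\tilde\theta(w)\Phi$. Then the isomorphism holds for $W_F$.*

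The next theorem shows that the hypothesis is met in many wild situations.

**Theorem 1.3.** *Rigid pairs arise from each of the following data:*

1. *the stable functionals defining the epipelagic representations of Reeder and Yu, for every $p$;*
2. *suitable characters, of arbitrarily large depth, of any elliptic maximal torus split by a totally ramified extension, for $G$ semisimple, $\operatorname{char}F=0$ and $p\neq2$;*
3. *Carayol's representations of $\mathrm{GL}_n(F)$ whose Swan conductor is odd and prime to $n$, for every $p$, and their analogues for classical groups when $p\ne2$.*

Theorem 1.2 has two limitations. It does not cover data that involve a Heisenberg representation without an invariant polarization, or a cuspidal representation of a non-abelian finite reductive group. It also determines $V\circ\phi_\pi$ for all $V$, which for some groups is slightly less than the conjugacy class of $\phi_\pi$.

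The key step is that condition (c) forces $H_c\to H$ to be an isomorphism on every tube, in families (Theorem 3.2). This replaces the properness that is lost at non-parahoric level. It lets us show that $V\mapsto\bigoplus_wH_w(V)$ is monoidal, and then evaluate excursion operators. In particular, the equality $\sum_w\dim H_w(V)=\dim V$ is obtained without computing any cohomology group.

Several ideas come from earlier work. The role of $H_c\to H$ is taken from [Mi]. The degeneration of $\mathcal S_V\boxtimes\mathcal L$ is modelled on Gaitsgory's central sheaves [Ga]; see [AGLR] for mixed characteristic and [GL] for deep level over function fields. Deducing cleanness from equivariance is the method of [HNY]. The comparison of tubes with shtukas through a space of loops resembles Gleason's local model diagram [Gl].

In Section 2 we define the tubes, and in Section 3 we prove cleanness. Section 4 treats fusion, and Section 5 proves Theorem 1.2. Sections 6 and 7 prove Theorem 1.3.

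## 2. Tubes in the affine Grassmannian

We work with small v-stacks over $k$ and use the formalism of [Sc]. All functors are derived. A perfect scheme $Z$ is regarded as the v-sheaf $\operatorname{Spa}(R,R^+)\mapsto Z(R)$.

The coefficient ring is $\Lambda=\mathcal O_E/\ell^j$, where $E/\mathbb Q_\ell$ is finite and so large that $\sqrt q$, $\theta$ and $V$ are defined over $\mathcal O_E$. Cohomology with $\overline{\mathbb Q}_\ell$-coefficients means the limit over $j$, tensored with $\overline{\mathbb Q}_\ell$. In Sections 2–5, the pair $(P,\theta)$ is rigid.

Let $I=\{1\}$ or $\{1,2\}$. Put $B=(\operatorname{Spd}\mathcal O_{\breve F})^I$ and $B_\eta=(\operatorname{Spd}\breve F)^I$. For $S=\operatorname{Spa}(R,R^+)$ over $B$, put
$$W^+=W(R^+),\qquad \mathfrak m=\bigcup_u[u]W^+,$$
where $u$ runs through the pseudo-uniformizers.

The $i$th leg is cut out by an element $\xi_i\in W^+$, which we choose congruent to $\varpi$ modulo $\mathfrak m$. We call $S$ *special* if all legs are at $\varpi=0$. Put $\xi=\prod_i\xi_i$, and let $\widehat W$ be the $\varpi\xi$-adic completion of $W^+[1/[u]]$. The ring $W^+/[u]$ has no $\varpi$-torsion, and $W^+/\xi$ has no $[u]$-torsion. The latter gives
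$$W^+[1/\xi]\cap\widehat W=W^+.\tag{2.1}$$

Put $\mathbf L^+(S)=\mathcal G(\widehat W)$ and $\mathbf L(S)=\mathcal G(\widehat W[1/\xi])$. Completion along $\varpi$ gives $e\colon\mathbf L^+\to L^+\mathcal G$, and we set $\mathbf L_P^+=e^{-1}(P)$. For special $S$ we have $\mathbf L=LG$ and $\mathbf L^+_P=P$. Over $B_\eta$ we have
$$\mathbf L=L_\xi G\times L^+\mathcal G,\qquad\mathbf L_P^+=L_\xi^+G\times P,\tag{2.2}$$
where $L_\xi G$ is the loop group along the legs. There $e$ extends to $\mathbf L$ as the second projection.

Fix a closed immersion $\mathcal G\hookrightarrow\mathrm{GL}_M$ with quasi-affine quotient ([PR, Proposition 1.3], [PZ, Corollary 11.7]). By Beauville–Laszlo gluing, $\mathbf L/\mathbf L^+$ is the Beilinson–Drinfeld Grassmannian of $\mathcal G$. It is locally closed in that of $\mathrm{GL}_M$.

A loop $A$ is *bounded by $m$* if $\xi^mA^{\pm1}$ have entries in $\widehat W$. All our sheaves have bounded support, and we tacitly restrict to loops bounded by a large $m$. With this convention, $\mathbf L/\mathbf L_P^+\to B$ is separated, representable in locally spatial diamonds, and of finite dimension.

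**Definition 2.1.** For $w\in G(\breve F)$, let $\mathcal A_w(S)$ be the set of $A\in\mathcal G(W^+[1/\xi])$ whose image in $G((W^+/\mathfrak m)[1/\varpi])$ is $w$. Let $\mathcal A^+(S)$ be the kernel of $\mathcal G(W^+)\to\mathcal G(W^+/\mathfrak m)$. Put
$$\mathcal A_P^+=\mathcal A^+\cap\mathbf L^+_P,\qquad Y_w=\mathcal A_w/\mathcal A^+_P.$$
Over $B_\eta$, put
$$\mathcal A_{w,P}=\mathcal A_w\cap e^{-1}(P),\qquad X_w=\mathcal A_{w,P}/\mathcal A_P^+.$$
If $u$ is a pseudo-uniformizer on $S$ with all $\xi_i\equiv\varpi\bmod[u]$, let $Y_w(u)\subset Y_{w,S}$ be the image of the loops congruent to $w$ modulo $[u]$.

The map $e$ sends $\mathcal A_P^+$ into the formal neighborhood of $1$ in $P$, where $\mathcal L$ is canonically trivial. Hence $e^*\mathcal L$ descends to a local system $\mathcal L_w$ on $X_w$.

**Lemma 2.2.**

*(i) Pull-back along an $\mathcal A^+_P$-torsor is fully faithful on $D^+_{\text{ét}}$.*

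*(ii) The map $Y_w\to\mathbf L/\mathbf L_P^+$ is an open immersion, and $Y_w\to B$ is partially proper. The space $X_w$ is closed in $Y_{w,\eta}$ and open in $\mathrm{Gr}_G$.*

*(iii) $Y_w(u)$ is a quasi-compact open subspace whose closure lies in $Y_w(u^{1/p})$. For special $S$, the intersection of all $Y_w(u^a)$ is the section $w$.*

*Proof.* (i) Étale coordinates at the identity and Hensel's lemma give $\mathcal A^+\cong\mathfrak m^{\dim G}$. By the Teichmüller expansion, $\mathcal A_P^+$ is then a product of two factors. One is the formal neighborhood of $1$ in a finite-dimensional quotient of $P$, which is an open polydisc. The other is an increasing union of countable products of closed discs. The claim follows from the acyclicity of discs and the continuity of étale cohomology.

We next prove that $Y_w(u)$ is quasi-compact and open. By (2.1), the map $Y_w\to\mathbf L/\mathbf L^+_P$ is injective, and $\xi^mA^{\pm1}$ have entries in $W^+$ for every bounded $A\in\mathcal A_w$. So $Y_w(u)$ is the image of a closed subspace of a countable product of closed discs, and is quasi-compact. We prove openness in three steps.

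*The case $\mathcal G=\mathrm{GL}_M$ and $P=L^+\mathcal G$.* Put $w'=\varpi^{m|I|}w$. For a bounded lattice $\Xi$, the determinant of $\xi^m\Xi$ is v-locally generated by a product $\delta$ of the $\xi_i$. The number $d$ of factors is locally constant. We claim that $\Xi\in Y_w(u)$ if and only if

- $d=v(\det w')$, and
- the columns of $w'$ lie v-locally in $\xi^m\Xi+[u](W^+)^M$.

Necessity follows from (2.1). Conversely, take a matrix $A'\equiv w'\bmod[u]$ over $W^+$ with columns in $\xi^m\Xi$. Then $\delta^{-1}\det A'$ lies in $W^+$ by (2.1). It is a unit modulo $[u]$, hence a unit. Thus $\xi^{-m}A'$ is the required basis of $\Xi$.

Both conditions are open. Indeed, the image of $[u]W^+$ in $\widehat W/\xi^{2m}$ is a successive extension of discs inside a successive extension of affine lines, so it is an open subgroup.

*The case $P=L^+\mathcal G$.* It suffices to show that $Y_w(u)$ is the inverse image of the corresponding set for $\mathrm{GL}_M$. Let $g\in\mathbf L(S)$, and suppose that $A\in\mathrm{GL}_M(W^+[1/\xi])$ satisfies $A\equiv w\bmod[u]$ and $A^{-1}g\in\mathrm{GL}_M(\widehat W)$.

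Embed $Q=\mathrm{GL}_M/\mathcal G$ as an open subscheme of an affine scheme $\overline Q$. The point $A^{-1}\mathcal G=A^{-1}g\mathcal G$ lies in $\overline Q(W^+)$ by (2.1). It is the base point modulo $[u]$, so it lies in $Q(W^+)$. By smoothness it lifts to some $h\in\mathrm{GL}_M(W^+)$ with $h\equiv1\bmod[u]$. Then $Ah\in\mathcal G(W^+[1/\xi])$ is congruent to $w$ and represents $g\mathbf L^+$.

*The general case.* Work v-locally over the open set just obtained, and choose a representative $A$. Then $\mathbf L/\mathbf L^+_P$ becomes a product with $L^+\mathcal G/P$. The subset $Y_w(u)$ becomes the orbit of the base point under $\ker(\mathcal G(W^+)\to\mathcal G(W^+/[u]))$. This group has open image in every finite-dimensional quotient of $L^+\mathcal G$, so the orbit is open.

The $Y_w(u)$ cover $Y_w$, so $Y_w$ is open. The functor $\mathcal A_w$ does not depend on $R^+$, and $[u]W(R^\circ)\subset[u^{1/p}]W^+$. This gives partial properness and the assertion on closures.

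At a special geometric point, a class in every $Y_w(u^a)$ has representatives converging to $w$. It equals $w$ by separatedness. Finally, (2.2) shows that $X_w$ is the intersection of $Y_w$ with $\mathrm{Gr}_G\times\{1\}$ in $\mathrm{Gr}_G\times L^+\mathcal G/P$. ∎

## 3. Cleanness

Since $\mathcal L$ is multiplicative, it defines a central extension $\widetilde{\mathbf L}{}^+_P$ of $\mathbf L^+_P$ by the finite group $\theta(H)$. For a small v-sheaf $T\to B$, let $D_\theta(T)$ be the category of bounded below complexes on $\mathbf L_T$, with bounded support, that are $(\mathbf L^+_P,e^*\mathcal L)$-equivariant on both sides. Precisely, these are complexes on $[\widetilde{\mathbf L}{}^+_P\backslash\mathbf L_T/\widetilde{\mathbf L}{}^+_P]$ on which both copies of $\theta(H)$ act as they do on $e^*\mathcal L$.

The extension splits canonically over $\mathcal A_P^+$. Hence $\mathcal K\in D_\theta(T)$ restricts to a complex on $Y_{w,T}$, again denoted by $\mathcal K$.

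On a bounded part of $\mathbf L/\widetilde{\mathbf L}{}^+_P$, the left action factors through a cohomologically smooth quotient with pro-unipotent kernel, and passing to this quotient does not change the category [FS, VI.1.12, VI.4.1]. By smooth base change, restriction to $Y_w$ therefore commutes with $j_*$ for every open immersion $j\colon T\to T'$ over $B$.

**Lemma 3.1.** *If $T$ is a special geometric point, every $\mathcal K\in D_\theta(T)$ is supported on $NP$. Its restriction to $Y_w$ is supported at $w$.*

*Proof.* Let $g\notin NP$ be a geometric point of $LG$. By (c), equivariance gives an isomorphism $\mathcal M\otimes\mathcal K_g\cong\mathcal K_g$ on the identity component of the stabilizer of $g$, where $\mathcal M$ is a non-trivial local system of rank one. It stays non-trivial on the associated v-sheaf, because analytification preserves connectedness. Its order is prime to $\ell$, so $\mathcal K_g=0$. The only point of $N/P(k)$ in $Y_w$ is $w$. ∎

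**Theorem 3.2.** *Let $w\in N$, and let $f\colon Y_{w,T}\to T$ be the projection. For every $\mathcal K\in D_\theta(T)$, the map $f_!\mathcal K\to f_*\mathcal K$ is an isomorphism.*

*Proof.* It suffices to compare sections over each affinoid perfectoid $S=\operatorname{Spa}(R,R^+)$ over $T$. Choose a pseudo-uniformizer $t$ with all $\xi_i\equiv\varpi\bmod[t]$. For $b\in\mathbb Z[1/p]$ with $0<b\le1$, let $\mathcal K_b$ be the extension by zero of $\mathcal K|_{Y_w(t^b)}$. We must prove that
$$\varinjlim_{b\to0}R\Gamma(Y_{w,S},\mathcal K_b)\longrightarrow R\Gamma(Y_{w,S},\mathcal K)\tag{3.1}$$
is an isomorphism. We do so by adding a boundary over the special fiber.

The map $S\to B$ extends to $S^+=\operatorname{Spd}(R^+,R^+)$. The open immersion $j\colon S\to S^+$ has complement $\{t=0\}$, and all points of this complement are special. Put $Z=\operatorname{Spd}k((u))$ and $Y=Y_{w,S^+}\times Z$.

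For $a\in\mathbb Z[1/p]_{>0}$, the locus $\{|t|\le|u^a|\}$ in $S^+\times Z$ is affinoid perfectoid. Let $Y(a)$ be the subspace $Y_w(u^a)$ over this locus. By Lemma 2.2, the $Y(a)$ are quasi-compact open subspaces covering $Y$, and the closure of $Y(pa)$ lies in $Y(a)$. Their intersection is the section $w$ over $\{t=0\}$. Let $Y^\circ$ be the complement of this section.

The Frobenius $\varphi_Z$ of $Z$ rescales $a$ by $q$. Every quasi-compact subset of $Y^\circ$ lies in some $Y(a)\setminus Y(a')$. Moreover, the translates of the quasi-compact set $Y(1)\setminus Y(q)$ cover $Y^\circ$. Hence $Y^\circ/\varphi_Z^{\mathbb Z}$ is a spatial diamond. Its cohomology commutes with filtered colimits of complexes that are uniformly bounded below.

Apply Lemma 3.1 to $j_*\mathcal K\in D_\theta(S^+)$, and use smooth base change for $Z$. We obtain
$$j_*\mathcal K=j_!\mathcal K=\varinjlim_bj_!\mathcal K_b\quad\text{on }Y^\circ.$$
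On the neighborhood $\{|t^b|\le|u^a|\}$ of $\{t=0\}$, the support of $\mathcal K_b$ lies in $Y(a)$. This holds for every $a$, so the closure of this support in $Y^\circ$ misses $\{t=0\}$. Thus $j_!\mathcal K_b=j_*\mathcal K_b$ on $Y^\circ$.

Taking cohomology on $Y^\circ/\varphi_Z^{\mathbb Z}$ proves (3.1) with $Y_{w,S}$ replaced by $Y_{w,S}\times Z/\varphi_Z^{\mathbb Z}$.

Now $Z/\varphi_Z^{\mathbb Z}$ is the space $\mathrm{Div}^1$ of the field $\mathbb F_q((u))$. It is proper and cohomologically smooth over $k$ [FS, II.1.21]. Its cohomology has $H^0=\Lambda$, which splits off because $\Lambda$ is self-injective. By base change and the projection formula, (3.1) is a direct summand of the isomorphism just proved. ∎

We write $\Gamma_w(\mathcal K)=f_!\mathcal K=f_*\mathcal K$. For a representation $U$ of $({}^LG)^I$, the decomposition (2.2) defines $\mathcal S_U\boxtimes\mathcal L\in D_\theta(B_\eta)$, where $\mathcal L$ is extended by zero to $L^+\mathcal G$. Its restriction to $Y_w$ is the sheaf $\mathcal S_U\otimes\mathcal L_w$ on $X_w$. Put
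$$R_w(U)=\Gamma_w(\mathcal S_U\boxtimes\mathcal L).$$

**Corollary 3.3.**

*(i) $\Gamma_w$ commutes with arbitrary base change and with $j_*$, and satisfies the projection formula.*

*(ii) $R_w(U)$ is locally constant with perfect stalks. It vanishes for all but finitely many $w\in N/P(k)$.*

*Proof.* Each assertion of (i) holds for $f_!$ or for $f_*$.

For (ii), the complex $\mathcal F=\mathcal S_U\otimes\mathcal L_w$ is universally locally acyclic over $B_\eta$. Its Verdier dual $\mathbb D\mathcal F$ has the same form for the rigid pair $(P,\theta^{-1})$. By [FS, IV.2.19] and Theorem 3.2, for $\mathcal B\in D^+_{\text{ét}}(B_\eta)$ we have
$$R\mathcal Hom(f_!\mathcal F,\mathcal B)=f_*(\mathbb D\mathcal F\otimes f^*\mathcal B)=f_!\mathbb D\mathcal F\otimes\mathcal B.$$
So $f_!\mathcal F$ is dualizable, hence locally constant with perfect stalks. The last assertion follows from (b), since a bounded loop has bounded reduction. ∎

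In particular $H_w(V)$ is finite-dimensional, and it is also the cohomology of $X_{w,C}$ without supports.

## 4. Fusion

We recall the fusion product from [FS, VI.9]. The sheaf $\mathcal S_{V\boxtimes V'}$ is the convolution of $\mathcal S_V$ and $\mathcal S_{V'}$, in either order. Where the legs are distinct, each order identifies it with $\mathcal S_V\boxtimes\mathcal S_{V'}$. The two identifications differ by the sign $\varepsilon=(-1)^{|V||V'|}$.

Let $A_i\in\mathcal A_{w_i,P}$ have its pole at the $i$th leg. Pull-back along $(A_1,A_2)\mapsto A_1A_2$, followed by the adjunction map for convolution, gives
$$\mu_{w_1,w_2}\colon R_{w_1w_2}(V\boxtimes V')\to R_{w_1}(V)\boxtimes R_{w_2}(V').$$
Here the target is identified using Lemma 2.2 (i) and Corollary 3.3. In the same way, $(A_1,A_2)\mapsto A_2A_1$ gives
$$\mu'_{w_1,w_2}\colon R_{w_2w_1}(V\boxtimes V')\to R_{w_1}(V)\boxtimes R_{w_2}(V').$$

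Conjugation by $w_1\in N$ preserves $P$ and $\mathcal L$. It therefore maps $\mathcal A_{w_2,P}$ to $\mathcal A_{w_1w_2w_1^{-1},P}$, and induces
$$\operatorname{Ad}(w_1)\colon R_{w_2}(V')\to R_{w_1w_2w_1^{-1}}(V').$$

**Theorem 4.1.** *Fix $w\in N$. Let $w_1$ run through representatives of $N/P(k)$, and put $w_2=w_1^{-1}w$. Then*
$$\mu\colon R_w(V\boxtimes V')\to\bigoplus_{w_1}R_{w_1}(V)\boxtimes R_{w_2}(V')$$
*is an isomorphism. On cohomology sheaves we have*
$$\mu'_{w_1,\,w_1w_2w_1^{-1}}=\varepsilon\,(1\otimes\operatorname{Ad}(w_1))\circ\mu_{w_1,w_2}.\tag{4.1}$$

*Proof.* Fix the second leg at $\operatorname{Spd}C$. All the complexes are locally constant, and $\operatorname{Spd}\breve F\times\operatorname{Spd}C$ is connected. So it suffices to prove both assertions at one geometric point. We let the first leg approach $\varpi=0$.

Let $0$ be the point $\varpi=0$ of $\operatorname{Spd}\mathcal O_{\breve F}\times\operatorname{Spd}C$. Let $T$ be an open neighborhood of $0$ on which the legs are distinct, and $j\colon T\setminus\{0\}\to T$ the inclusion. Over $T$, the two-leg group $\mathbf L$ is the product of the one-leg group $\mathbf L$ and $L_{\xi_2}G$. Every one-leg object $\mathcal K\in D_\theta(T')$, with $T'\to T$, thus gives a two-leg object $\mathcal K\boxtimes\mathcal S_{V'}$.

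Consider the two maps $\mathcal A_{w_1}\times\mathcal A_{w_2,P}\to\mathcal A_w$ given by
$$(A_1,A_2)\mapsto A_1A_2,\qquad(A_1,A_2)\mapsto(w_1A_2w_1^{-1})A_1.$$
The loop $A_2$ lies in the group $\mathbf L_P^+$ of the first leg, and $A_1$ lies in $L^+_{\xi_2}G$. By equivariance, both pull-backs of $\mathcal K\boxtimes\mathcal S_{V'}$ are $\mathcal K\boxtimes(\mathcal S_{V'}\otimes e^*\mathcal L)$. We obtain two maps
$$\alpha,\alpha'\colon\Gamma_w(\mathcal K\boxtimes\mathcal S_{V'})\to\bigoplus_{w_1}\Gamma_{w_1}(\mathcal K)\otimes R_{w_2}(V'),$$
natural in $\mathcal K$ and $T'$. For $\mathcal K=\mathcal S_V\boxtimes\mathcal L$, they are $\mu$ and $\varepsilon(1\otimes\operatorname{Ad}(w_1))^{-1}\mu'$.

*The case $T'=\{0\}$.* By Lemma 3.1, $\Gamma_{w_1}(\mathcal K)$ is the stalk $\mathcal K_{w_1}$. Also, if $A$ lies in the support of $\mathcal K\boxtimes\mathcal S_{V'}$, its image in $LG$ lies in some $w_1P$. Then $w_1^{-1}A$ has no pole along $\varpi=0$, and belongs to $\mathcal A_{w_2,P}$. So the support in $Y_w$ is contained in the disjoint union of the closed subspaces $w_1X_{w_2}$. Restricting to $A_1=w_1$ shows that $\alpha$ is an isomorphism.

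The two maps of spaces agree on $A_1=w_1$. The two identifications of sheaves use right and left equivariance respectively. They differ by the pull-back, under $e\colon\mathcal A_{w_2,P}\to P$, of an automorphism of the constant complex $\mathcal K_{w_1}$ on $P$ which is the identity at $1$.

For a character $\chi$ of $G_{\breve F}$, the element $\chi(A_2)$ is a fixed power of $\xi_2$ times a unit with fixed reduction modulo $\mathfrak m$. Hence the torus component of $e(A_2)$ stays in finitely many residue discs. By (a), the map $e$ factors through a finite disjoint union of acyclic open subspaces of $P$. On each of them the automorphism is constant, and it is the identity because $P$ is connected. Thus $\alpha=\alpha'$.

*Passage to the generic fiber.* Let $\mathcal B$ be a dualizable complex on $T\setminus\{0\}$, and take
$$\mathcal K=j_*\bigl((\mathcal S_V\boxtimes\mathcal L)\otimes\mathcal B\bigr).$$
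The source and target of $\alpha$ commute with $j_*$ and with restriction to $0$. This follows from Corollary 3.3 and the universal local acyclicity of $\mathcal S_{V'}$.

Write $\Psi$ for the stalk of $j_*$ at $0$, and let $\alpha,\alpha'$ now denote the maps for $\mathcal S_V\boxtimes\mathcal L$. By the previous case, $\Psi(\alpha\otimes\mathcal B)$ is an isomorphism and equals $\Psi(\alpha'\otimes\mathcal B)$.

Take for $\mathcal B$ the dual of the cone of $\alpha$. The identity of that cone then vanishes on a punctured étale neighborhood of $0$, so $\alpha$ is an isomorphism there. Next take for $\mathcal B$ the dual of the source of $\alpha$. Applying both maps to the identity section gives $\alpha=\alpha'$ on such a neighborhood. ∎

Restricting to the diagonal, we obtain natural isomorphisms
$$H_w(V\otimes V')\cong\bigoplus_{w_1}H_{w_1}(V)\otimes H_{w_2}(V').\tag{4.2}$$
They are associative, because multiplication of loops and convolution are. For the trivial representation, $H_1(\mathbf 1)=\overline{\mathbb Q}_\ell$ is a unit, and $H_w(\mathbf 1)=0$ for $w\notin P(k)$.

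By (4.1), the commutativity constraint $V\otimes V'\to V'\otimes V$ acts by
$$x\otimes y\mapsto\varepsilon\,(-1)^{\deg x\deg y}\operatorname{Ad}(w_1)y\otimes x\qquad(x\in H_{w_1}(V)).\tag{4.3}$$

**Corollary 4.2.** *The operator $\operatorname{Ad}(w)$ acts on $H^i_w(V)$ by $(-1)^{i+|V|}$.*

*Proof.* The map (4.3) is an involution of $H_w(V)^{\otimes2}$. Hence $\operatorname{Ad}(w)\otimes\operatorname{Ad}(w)=1$, and $\operatorname{Ad}(w)$ is a scalar $c=\pm1$.

On the summand $H_w^i(V)^{\otimes r}$ of $H_{w^r}(V^{\otimes r})$, each adjacent transposition acts as $c(-1)^{i+|V|}$ times the ordinary flip. If this sign were $-1$, the antisymmetrizer would act as the ordinary symmetrizer, which is non-zero when $H^i_w(V)\neq0$. But the antisymmetrizer kills $V^{\otimes r}$ for $r>\dim V$. ∎

Let $c_w\in H_w(V)\otimes H_{w^{-1}}(V^\vee)$ be the components of the image of $1$ under the coevaluation $\mathbf 1\to V\otimes V^\vee$.

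**Corollary 4.3.** *For a degree-preserving endomorphism $\gamma$ of $H_w(V)$, the evaluation $V\otimes V^\vee\to\mathbf 1$ sends $(\gamma\otimes1)c_w$ to the ordinary trace of $\gamma$.*

*Proof.* Let $e_w\colon H_{w^{-1}}(V^\vee)\otimes H_w(V)\to\overline{\mathbb Q}_\ell$ be induced by $V^\vee\otimes V\to\mathbf 1$. Apply (4.2) to the composite $V\to V\otimes V^\vee\otimes V\to V$, which is the identity. Since $H_{w'}(\mathbf 1)=0$ for $w'\notin P(k)$, we get $(1\otimes e_w)(c_w\otimes x)=x$ for all $x\in H_w(V)$. Hence $e_w$ sends the ordinary flip of $(\gamma\otimes1)c_w$ to $\operatorname{tr}\gamma$.

By Corollary 4.2, the map (4.3) is the ordinary flip on the degree $0$ part of $H_w(V)\otimes H_{w^{-1}}(V^\vee)$. ∎

## 5. The Fargues–Scholze parameter

We first state what we use from [FS, IX.2, IX.4, IX.5].

Let $\Pi$ be a smooth $\Lambda$-representation of $G(F)$. Regard it as a sheaf on the open stratum of $\mathrm{Bun}_G$ given by the trivial bundle $\mathcal E_1$, and extend it by zero. For a representation $U$ of $({}^LG)^I$, the fiber of the Hecke transform $T_U\Pi$ at $\mathcal E_1$ is the cohomology of the space of modifications $g\colon\mathcal E_1\dashrightarrow\mathcal E'$, with coefficients in $\Pi(\mathcal E')\otimes\mathcal S_U(g)$. This fixes our normalization of $\mathcal S_U$ with respect to $g\mapsto g^{-1}$.

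This fiber is a complex on $(\mathrm{Div}^1)^I$, where $\mathrm{Div}^1=\operatorname{Spd}\breve F/\varphi^{\mathbb Z}$. It becomes constant on $(\operatorname{Spd}C)^I$. Its $H^0$ is therefore a representation $M(U)$ of $G(F)\times W_F^I$.

For $\tau\in W_F$, the excursion operator
$$z_\tau\colon\Pi\xrightarrow{\mathrm{coev}}M(V\boxtimes V^\vee)\xrightarrow{(\tau,1)}M(V\boxtimes V^\vee)\xrightarrow{\mathrm{ev}}\Pi$$
comes from an element of the Bernstein center over $\mathcal O_E$. That element acts on an irreducible $\overline{\mathbb Q}_\ell$-representation $\pi$ by $\operatorname{tr}(\tau\mid V\circ\phi_\pi)$.

We take $\Pi=\operatorname{c-Ind}_H^{G(F)}\theta$, and write $\mathrm{pr}\colon\Pi\to\theta$ for evaluation at $1$. Let $B^\circ\subset B_\eta$ be the open locus where no leg is a translate of another by a non-zero power of $\varphi$.

**Proposition 5.1.** *There are $I_F^I$-equivariant maps $r\colon M(U)\to H^0(R_1(U)_C)$ for $U=V$ and $U=V\boxtimes V'$. They are natural in the representations and compatible with restriction to the diagonal. For $U=\mathbf 1$ we have $r=\mathrm{pr}$.*

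*Proof.* Let $S$ be affinoid over $B^\circ$ and $A\in\mathcal A_{1,P}(S)$. Put $\mathcal Y_S=\operatorname{Spa}W^+\setminus\{[u]=0\}$. The loop $A$ is regular on a neighborhood of $\varpi=0$ in $\mathcal Y_S$. On this neighborhood with $\varpi=0$ removed, the trivial torsor with Frobenius $A\varphi$ defines a $G$-bundle $\mathcal E^A$ on the Fargues–Fontaine curve.

The solutions $h\in P$ of $h=e(A)\varphi(h)$ form an $H$-torsor over $S$. They converge near $\varpi=0$ by [SW, Theorem 12.3.4, Proposition 22.6.1], whose proofs apply to any $F$. So they trivialize $\mathcal E^A$, and $\mathrm{pr}$ induces a map $\Pi(\mathcal E^A)\to e^*\mathcal L$.

Since $A\equiv1\bmod[u]$ for some $u$, the product
$$g(A)=A\,\varphi(A)\,\varphi^2(A)\cdots$$
converges on $\mathcal Y_S\setminus\{\varpi=0\}$, with poles along the $\varphi^j(\xi)$ for $j\ge0$. It satisfies $g(A)=A\varphi(g(A))$, and thus defines a modification $\mathcal E_1\dashrightarrow\mathcal E^A$.

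Over $B^\circ$, the factor $\varphi(g(A))$ is regular along $\xi$. Hence $g(A)$ and $A$ define the same point of the local Hecke stack. Pull-back along $A\mapsto g(A)$ and Lemma 2.2 (i) now give a map from the fiber of $T_U\Pi$ at $\mathcal E_1$ to $R_1(U)$, over $B^\circ$.

Both complexes are constant on $(\operatorname{Spd}C)^I$, the second by Theorem 4.1. The inverse image of $B^\circ$ in $(\operatorname{Spd}C)^I$ is connected. Indeed, for two legs it is the limit, over finite $F'/\breve F$, of the connected curves $\operatorname{Spd}F'\times\operatorname{Spd}C$, each with a discrete set of classical points removed [FS, II.1]. This inverse image contains the diagonal and is stable under $I_F^I$. Taking sections gives $r$, and the stated properties follow from the construction. ∎

For $x\in M(V\boxtimes V^\vee)$, write $r(x)_w=\mu_{w,w^{-1}}r(x)$. Let $\Phi_1$ be the partial Frobenius structure of $T_{V\boxtimes V^\vee}\Pi$ at the first leg.

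**Lemma 5.2.** *For $w\in J$ we have $r(\Phi_1x)_w=(\Phi\otimes\operatorname{Ad}(w)^{-1})\,r(w\cdot x)_w$.*

*Proof.* It suffices to check this where the legs have distinct images in $\mathrm{Div}^1$. Let $A_1\in\mathcal A_{w,P}$ and $A_2\in\mathcal A_{w^{-1},P}$. Put
$$A=A_1A_2,\qquad A'=A_2\varphi(A_1)=A_1^{-1}A\varphi(A_1).$$
The legs of $A'$ are $\varphi(\xi_1)$ and $\xi_2$. Since $\varphi^j(A_1)$ tends to $w$, we have
$$g(A')=A_1^{-1}\,g(A)\,w.$$
Thus $A_1$ identifies $\mathcal E^{A'}$ with $\mathcal E^A$, and the modification $g(A')$ with the translate of $g(A)$ by $w\in\operatorname{Aut}(\mathcal E_1)$.

The $H$-torsors correspond under $h\mapsto e(A_1)^{-1}h$. By multiplicativity, this gives a map
$$\mathcal L_{e(A_1)}\otimes\mathcal L_{e(A_2)}\to\mathcal L_{\varphi e(A_1)}\otimes\mathcal L_{e(A_2)}.$$
It equals $\Phi\otimes1$, since both are isomorphisms of rank one local systems on $P\times P$ which agree at $(1,1)$.

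The local modifications at the legs change from $(A_1,A_2)$ to $(\varphi(A_1),A_2)$, and the order of convolution is reversed. Therefore
$$\mu'_{w,w^{-1}}r(\Phi_1x)=\varepsilon\,(\Phi\otimes1)\,r(w\cdot x)_w.$$
Now apply (4.1). ∎

*Proof of Theorem 1.2.* All the maps above are compatible with change of $\Lambda$, so we may pass to the limit and extend scalars to $\overline{\mathbb Q}_\ell$.

(i) For $v\in\Pi$, Proposition 5.1 gives $r(\mathrm{coev}\,v)_w=\mathrm{pr}(v)\,c_w$. For $\tau\in I_F$, Proposition 5.1 and Corollary 4.3 then give
$$\mathrm{pr}(z_\tau v)=\sum_{w\in N/P(k)}\operatorname{tr}(\tau\mid H_w(V))\,\mathrm{pr}(v).$$
Apply this to all translates of $v$. It shows that $z_\tau$ acts on $\Pi$ by the scalar $\sum_w\operatorname{tr}(\tau\mid H_w(V))$.

Since $\pi$ is a quotient of $\Pi$, this scalar is $\operatorname{tr}(\tau\mid V\circ\phi_\pi)$. The two representations of $I_F$ have the same character, and $(V\circ\phi_\pi)|_{I_F}$ is semisimple. This proves (i).

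(ii) Choose the representatives $w$ in $J$. Suppose that $\tau\in W_F$ acts through the $d$th power of the descent datum. Let $t_w(\tau)$ be its trace on $H_w(V)$ for the datum $(-1)^{i+|V|}\Phi$. Lemma 5.2 and Corollaries 4.2 and 4.3 give
$$\mathrm{pr}(z_\tau v)=\sum_wt_w(\tau)\,\mathrm{pr}(w^dv).$$
Regarding $v$ as a function on $G(F)$, this says that $(z_\tau v)(g)=\sum_wt_w(\tau)\,v(w^dg)$.

On the quotient $\operatorname{c-Ind}_J^{G(F)}\tilde\theta$ of $\Pi$, left translation by $w^d$ is multiplication by $\tilde\theta(w)^d$. As $\pi$ is a quotient of this representation,
$$\operatorname{tr}(\tau\mid V\circ\phi_\pi)=\sum_wt_w(\tau)\,\tilde\theta(w)^d.$$
The right-hand side is the character of the representation in (ii). ∎

## 6. Example I: epipelagic representations and wild tori

Fix a character $\psi$ of $F$ that is trivial on $\varpi\mathcal O_F$ but not on $\mathcal O_F$. We use two observations in this section and the next.

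First, suppose that $\theta$ factors through the $\mathbb F_q$-points of a commutative quotient of $P$. Then $\mathcal L$ is pulled back from the Lang isogeny of that quotient, and so it is multiplicative.

Second, the Lang sheaf of $\psi$ pulls back to the trivial sheaf under a linear form on a $W(K)$-lattice exactly when the form takes values in $\varpi W(K)$. Suppose that $P$ contains $\exp L$ or $1+L$ for a lattice $L\subset\mathfrak g$, and that $\mathcal L$ is given there by $\psi\langle\beta,X\rangle$. If $\mathcal L$ and its $g$-conjugate agree on $(P\cap gPg^{-1})^\circ$, then $\beta-g\beta$ lies in $(L\cap gL)^\perp=L^\perp+gL^\perp$. Here $\perp$ is taken with respect to $\varpi W(K)$. Thus
$$(\beta+L^\perp)\cap g(\beta+L^\perp)\ne\emptyset.\tag{6.1}$$

Let $G$ be semisimple and split over a tame extension. Let $x$ be a rational point of its building, and $r$ the first positive jump of the Moy–Prasad filtration at $x$. Let $\lambda$ be an $\mathbb F_q$-rational stable functional on $G_{x,r}/G_{x,r+}$. The epipelagic representations that [RY] attaches to $\lambda$ are those containing $\psi\circ\lambda$.

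**Proposition 6.1.** *The pair $(G_{x,r},\psi\circ\lambda)$ is rigid.*

*Proof.* We follow [RY, §2]. Let $N$ be the stabilizer of $\lambda$ in $G(\breve F)_x$. Stability implies that $N/P(k)$ is finite, so (a) and (b) hold. If $g$ fixes $x$, the two sheaves in (c) agree only if $g\lambda=\lambda$, that is, $g\in NP(K)$.

If $gx\ne x$, choose an apartment containing both points. By the Hilbert–Mumford criterion there is an affine root $a$ with $a(x)=r$ and $a(gx)>r$, such that $\lambda$ is non-zero on its root group. This connected group lies in $G_{x,r}\cap G_{gx,r+}$. On it $\mathcal L$ is non-trivial, while its $g$-conjugate is trivial. ∎

Now let $G$ be any semisimple group, with $\operatorname{char}F=0$ and $p\ne2$. Let $T$ be an elliptic maximal torus split by a totally ramified Galois extension, which may be wild. Identify $\mathfrak g$ with its dual by the Killing form, and take a regular element $\beta\in\mathfrak t$.

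The symplectic form $\langle\beta,[X,Y]\rangle$ on $\mathfrak t^\perp$ admits a self-dual lattice $L'$ stable under $T(\breve F)$. To see this, decompose $\mathfrak t^\perp$ according to Galois orbits of roots.

- A non-symmetric orbit and its negative give a hyperbolic space.
- A symmetric orbit gives a form $\operatorname{tr}_{F_a/F}(cx\bar y)$ with $\bar c=-c$. The field $F_a$ is tamely ramified over the fixed field of the involution, so both $c$ and the different of $F_a/F$ have odd valuation. Hence some fractional ideal is self-dual.

Choose a lattice $L_{\mathfrak t}\subset\mathfrak t$, and put $L_j=\varpi^j(L_{\mathfrak t}\oplus L')$ and $\beta_j=\varpi^{-2j}\beta$. Let $P=T^0\exp L_j$, where $T^0$ is the parahoric subgroup of $T$.

**Proposition 6.2.** *For large $j$, every character $\theta$ of $P(\mathbb F_q)$ extending $\exp X\mapsto\psi\langle\beta_j,X\rangle$ gives a rigid pair.*

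*Proof.* Put $N=T(\breve F)P(k)$. Since $T$ is anisotropic over $\breve F$, the group $P$ is pro-unipotent and $N/P(k)$ is finite.

By the Campbell–Hausdorff formula, $\exp X\mapsto\langle\beta_j,X\rangle\bmod\varpi$ is a homomorphism for large $j$. Its kernel is connected, and the quotient of $P$ by this kernel is commutative and centralized by $N$. This gives (a) and (b).

Self-duality says that $[\beta_j,\varpi^jL']$ is the $\mathfrak t^\perp$-part of $L_j^\perp$. By Hensel's lemma, for large $j$ every element of $\beta_j+L_j^\perp$ is conjugate under $\exp L_j$ to an element of $\beta_j+(\mathfrak t\cap L_j^\perp)$. The latter set consists of regular elements and is disjoint from its non-trivial Weyl translates. So (6.1) forces $g\in\exp L_j\cdot LT(K)\cdot\exp L_j=NP(K)$. ∎

## 7. Example II: Carayol representations

Let $G=\mathrm{GL}_n$. Let $\mathfrak A$ be an Iwahori order with radical $\mathfrak P$, and put $U^i=1+\mathfrak P^i$. Let $m>0$ be odd and prime to $n$, and put $s=(m+1)/2$. Take $\beta$ with $\beta\mathfrak A=\mathfrak P^{-m}$. Then $F[\beta]$ is a totally ramified extension of degree $n$, which may be wild or inseparable.

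Put $J=F[\beta]^\times U^s$, and let $\tilde\theta$ be a character of $J$ extending $1+X\mapsto\psi(\operatorname{tr}\beta X)$. Then $\pi=\operatorname{c-Ind}_J^{G(F)}\tilde\theta$ is irreducible and supercuspidal [Ca]. Let $P$ be the connected group $\mathcal O_{F[\beta]}^\times U^s$, and $\theta$ the restriction of $\tilde\theta$ to $P(\mathbb F_q)$. As always, $\ell$ is prime to the order of $\theta$.

**Proposition 7.1.** *The pair $(P,\theta)$ is rigid, with $N=JP(k)$.*

*Proof.* The kernel of $1+X\mapsto\operatorname{tr}\beta X\bmod\varpi$ on $U^s$ is connected. The quotient of $P$ by it is commutative and centralized by $N$. This gives (a) and (b).

For (c), we repeat Carayol's argument over $W(K)[1/\varpi]$. By (6.1), $g$ conjugates one element of $\beta U^s$ to another. Each of them has valuation prime to $n$, and so determines the lattice chain of $\mathfrak A$. Hence $g$ normalizes $\mathfrak A$, and $g\beta g^{-1}\in\beta U^s$.

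On each $\mathfrak P^i/\mathfrak P^{i+1}\cong K^n$, conjugation by $\beta$ is an $n$-cycle. Its fixed line is spanned by the $i$th power of a uniformizer of $F[\beta]$. Successive approximation gives $g\in NP(K)$. ∎

For $\mathrm{GL}_n$, the parameter $\phi_\pi$ is the usual Langlands parameter [FS, IX.7.4]. If $V$ is the standard representation, the valuation of $\det w$ singles out one coset $w$. Theorem 1.2 (ii) thus realizes the Langlands parameter of $\pi$, including Frobenius, in the cohomology of a rank one local system on one open subset of $\mathbb P^{n-1}$.

We pass to other groups by a geometric version of the Glauberman argument used by Stevens [St].

**Proposition 7.2.** *Let $(P,\theta)$ be a rigid pair for $G$, stable under an $F$-automorphism $\iota$ of finite order prime to $p$. Put $G'=(G^\iota)^\circ$ and $P'=(P^\iota)^\circ$. Then $(P',\theta|_{P'(\mathbb F_q)})$ is rigid for $G'$.*

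*Proof.* Put $N'=N\cap G'(\breve F)$. Conditions (a) and (b) are inherited, since $P^\iota/P'$ is finite.

Let $g\in LG'(K)\setminus N'P'(K)$. Then $g\notin NP(K)$. Indeed, $wP\cap LG'$ is defined over $k$ and is a finite union of cosets of $P'$, so each such coset has a $k$-point.

Let $U$ be the pro-unipotent part of $(P\cap gPg^{-1})^\circ$. The quotient of $\mathcal L$ by its $g$-conjugate is trivial on the central torus, so it is non-trivial on $U$. It defines a connected central extension $\widetilde U\to U$ by a non-trivial finite $p$-group, and $\iota$ lifts to $\widetilde U$ fixing the kernel.

The fixed points of an automorphism of order prime to $p$ on a connected unipotent group are connected. So $\widetilde U^\iota\to U^\iota$ is a non-trivial connected covering. Since $U^\iota\subset P'\cap gP'g^{-1}$, condition (c) follows. ∎

For $p\neq2$, apply this to the involution defining a symplectic or orthogonal group, with $\beta$ skew and $\theta$ invariant. Together with Propositions 6.1, 6.2 and 7.1, this proves Theorem 1.3.
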